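\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}

\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\Gm}{{{\mathbb G}_m}}
\newcommand{\Zet}{{\mathbb Z}}
\newcommand{\RE}{{\mathbb R}}
\newcommand{\Ce}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Pn}{{{\mathbb P}^n}}
\newcommand{\al}{\alpha}
\newcommand{\ca}{{\check\alpha}}
\newcommand{\crho}{{\check\rho}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\an}[1]{\langle #1\rangle}
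\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Quantum stability conditions for the Springer resolution]{Stability conditions for the Springer resolution and equivariant quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equivariant quantum cohomology of the Springer resolution is realized by Bridgeland stability conditions over the whole K\"ahler moduli space.

More precisely, let $\BB$ be the flag variety of a simple group, and let $\CC$ be the derived category of dilation equivariant coherent sheaves on $T^*\BB$ supported on $\BB$. Give the symplectic form any real weight $k\geq 0$. The quantum central charge, with its Gamma class and all Gromov--Witten corrections, is a solution of a Heckman--Opdam system. We lift it to a holomorphic map from the universal covering of the complement of the affine coroot hyperplanes to the space of stability conditions on $\CC$. The map commutes with the affine braid group. Over a real alcove the stable objects are the simple exotic sheaves.

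It follows that the dimension polynomials of irreducible restricted modules in large characteristic have hypergeometric deformations which are positive on the alcove for all $k\geq0$.
\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to prove, for the Springer resolution $X=T^*\BB$, the relation between stability conditions and quantum cohomology proposed by Bridgeland in \cite[\S 7]{Br2}: solutions of the quantum differential equation should be central charges of stability conditions, everywhere on the K\"ahler moduli space. The ordinary quantum product of $X$ is classical, so one has to work equivariantly for the dilation action of $\Ce^*$. The answer then depends on the weight $k$ of the symplectic form. Theorem \ref{thm1} establishes the relation for all simple groups and all real $k\geq 0$.

Anno, Bezrukavnikov and Mirkovi\'c \cite{ABM} found two parts of this picture, for all Slodowy slices. They joined the exotic $t$-structures of \cite{BM} into a family of stability conditions. Using \cite{BMO}, they also matched the braid group action on equivariant $K$-theory with the monodromy of the quantum connection. Their family has an auxiliary ``quasi-exponential'' central charge which does not involve Gromov--Witten invariants. It lives over a subset of the moduli space with free fundamental group, and they asked for a domain whose fundamental group is the affine braid group. For the Springer resolution, Theorem \ref{thm1} gives one family which has the exact quantum central charge, is defined over the whole moduli space, and passes through the regraded exotic $t$-structures.

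The second aim concerns modular representations. At $k=0$ the central charge of a simple exotic sheaf is the dimension polynomial of an irreducible restricted module \cite{BMR}, and this is why it is positive on the alcove. For $k>0$ it is a hypergeometric function with no evident interpretation as a dimension. We prove that it is still positive (Corollary \ref{pos}). Positivity and the existence of the stability conditions are proved together.

Stability conditions in which a grading shift rotates phases were introduced by Ikeda and Qiu \cite{IQ}. Their relation to twisted periods was established for quivers of type $A$ and affine type $A$ in \cite{BQS}, \cite{Ik1}, \cite{Wa}. The non-equivariant models for our statement are the results on Kleinian singularities \cite{Br3} and on the local projective plane \cite{BaM}. In higher dimension, existence of stability conditions on projective varieties is a recent theorem of Li \cite{Li}. It was extended in \cite{LLL} to arbitrary fields and to total spaces such as $T^*\BB$. These stability conditions are near large volume and have polynomial central charge.

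We use Li's stability conditions on projective space as an input. Pulling them back to $\DD$-modules in characteristic $p$ connects large volume to the exotic $t$-structures when $k=0$. (For another use of reduction modulo $p$ in this subject see \cite{LLPZ}.) The main difficulty is to change $k$. This moves phases by unbounded amounts, so Bridgeland's deformation theorem does not apply. We let $k$ vary slowly with the internal degree, and control the resulting deformation by a maximum principle modelled on Hartogs' continuity principle.

\section{Bridgeland stabilities for the Springer resolution}

Let $G$ be a simple simply connected group over $\Ce$, with Lie algebra $\g$, Weyl group $W$, weight lattice $\La\subset\h^*$ and flag variety $\BB$ of dimension $N$. The line bundle $\OO(\mu)$ is ample for regular dominant $\mu$. Let $\Gm$ act on $X=T^*\BB$ so that fiberwise linear functions have degree $2$. Set
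$$\CC=D^b(Coh^{\Gm}_{\BB}(X)),\qquad K=K^0(\CC)=K^0(\BB)[v^{\pm1}].$$
Here $v$ is the class of the functor $\an1$ which raises degrees by one. Sheaves on $\BB$ are viewed as objects of $\CC$ placed in degree zero. We write $pr:X\to\BB$ for the projection.

\subsection{The affine braid group and simple objects assigned to alcoves}
Let $U\subset\h^*$ be the complement of the hyperplanes $\an{\la,\ca}\in\Zet$, and let $\wt U$ be its universal covering. Alcoves are the components of $U\cap\h^*_\RE$, and $A_0$ is the fundamental alcove. Of two adjacent alcoves, the one on the side of the dominant chamber is said to lie \emph{above} the other. The set
$$\Omega=\{\la\in U\ |\ -\im\la \text{ is dominant}\}$$
is contractible and contains all alcoves. We fix a lifting of $\Omega$ to $\wt U$.

The liftings to $\wt U$ of elements of $W\ltimes\La$ form the extended affine braid group. Those lying over the affine Weyl group form $B_{aff}$. Let $b_A\in B_{aff}$ be the element taking $A_0\subset\Omega$ to $A\subset\Omega$. Put $T_s=b_{sA_0}$ for a finite simple reflection $s$, and $T_{s_0}=b_{s_0A_0}^{-1}$ for the affine one. If $A$ lies above $A'$ and their common wall has type $s$, then $b_{A'}=b_AT_s$. Let $\theta_\mu$ be the lifting of $\la\mapsto\la-\mu$ which preserves $\Omega$. For a simple root $\al$ and $s=s_\al$ we have
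\begin{equation}\label{bern}
T_s\theta_\mu=\theta_\mu T_s\ \text{ if }\an{\mu,\ca}=0,\qquad
T_s\theta_\mu=\theta_{\mu+\al}T_s^{-1}\ \text{ if }\an{\mu,\ca}=-1 .
\end{equation}

The extended group acts on $\CC$ by \cite{BR}. We normalize the grading shifts so that
\begin{equation}\label{norm}
\theta_\mu(F)=F\otimes\OO(\mu)\big\langle\an{\mu,2\crho}\big\rangle,\qquad
T_s(\OO_\BB(-\rho))=\OO_\BB(-\rho)\an2[1]\quad(s\neq s_0).
\end{equation}
The exotic $t$-structures of \cite{BM} are $\tau_A=b_A(\tau_{A_0})$. The heart of $\tau_{A_0}$ is the category of finite dimensional graded modules over a Koszul algebra \cite[\S\S 5.3--5.5]{BM}. So its simple objects are the $S\an m$, where $S$ runs over a finite set $\Irr(A_0)$ containing $\OO_\BB(-\rho)$, and
\begin{equation}\label{kos}
\Hom(S,S'\an m[n])=0\quad\text{unless }\ 0\leq m=n\leq 2N .
\end{equation}
We put $\Irr(A)=b_A(\Irr(A_0))$. All this is defined over a localized ring of algebraic integers. It therefore holds over $\overline{\mathbb F}_p$ for $p\gg0$, with the same classes in $K$ \cite[\S 5]{BM}.

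\begin{Lem}\label{wall}
Let $A$ lie above the adjacent alcove $A'$. Then $\Irr(A)$ splits into \emph{light} objects $L$ and \emph{heavy} objects $M$, so that $\Irr(A')$ consists of the objects $L\an2[1]$ and of extensions
$$0\to M'\an1\to\wt M\to M\to0$$
in the heart of $\tau_A$. Here $M'$ is a nonzero direct sum of light objects, and $M$ is the only simple quotient of $\wt M$.
\end{Lem}

We also call $L\an2[1]$ light and $\wt M$ heavy with respect to this wall.

\begin{proof}
We have to describe $T_s$ on $\Irr(A_0)$. First let $s=s_\al$ be finite, and put $\eps^\mu=[\OO_\BB(\mu-\rho)]$. By \eqref{bern} and \eqref{norm},
$$T_s\eps^\mu=-v^2\eps^\mu\ \text{ if }\an{\mu,\ca}=0,\qquad
(T_s-1)\eps^\mu=-(\eps^\mu+\eps^{s\mu})\ \text{ if }\an{\mu,\ca}=-1 .$$
Identify $\eps^\mu$ with $e^\mu\in H^*(\BB,\mathbb Q)$. The ring $H^*(\BB,\mathbb Q)^s$ is generated in degree two, because the invariant quadratic form allows one to eliminate $\al^2$. So it is spanned by the classes of the first kind, and also by the sums $\eps^\mu+\eps^{s\mu}$ of the second kind. The two kinds together span $K\otimes\mathbb Q$ over $\mathbb Q[v^{\pm1}]$. Thus $(T_s-1)(T_s+v^2)=0$, both eigenvalues have multiplicity $|W|/2$, and $T_s-1$ has rank $|W|/2$ even at $v^2=-1$. The same holds for $T_{s_0}$, which is conjugate to a finite $T_s$ in the extended group \cite[\S 2.1]{BM}.

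The ungraded statement is \cite[Proposition 1(c)]{ABM}. It says that $T_s^{\pm1}$ shifts light objects by $[\pm1]$. For heavy $M$ it says that $T_sM$ and $T_s^{-1}M$ lie in the heart, have $M$ as their top and socle respectively, and have no other heavy constituents. The quadratic relation now forces $T_sL=L\an2[1]$, and
$$[T_sM]=[M]+x,\qquad [T_s^{-1}M]=[M]+v^{-2}x,$$
where $x$ is a sum of shifted light classes. The algebra is positively graded, so $x$ lies in degrees $\geq1$ and $v^{-2}x$ lies in degrees $\leq-1$. Hence $x=v[M']$. Finally, at $v^2=-1$ the operator $T_s-1$ kills the light classes and has rank equal to the number of heavy ones. So $M'\neq0$.
\end{proof}

\subsection{The quantum central charge}
Consider the Heckman--Opdam system for the coroot system with multiplicity $-k$; see \cite{HO} and \cite[Part I]{HS}. Its second order operator is
$$\Delta_k=\Delta-2\pi k\sum_{\al>0}\cot(\pi\an{\la,\ca})\,\partial_\ca ,$$
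where $\partial_\ca$ is the derivative along the gradient of $\ca$. For $a\in\h$ near $0$, the Harish-Chandra series
$$\Phi_k(a;\la)=e^{2\pi i\an{\la,a+k\crho}}\Big(1+\sum_{\beta>0}c_\beta(a,k)e^{-2\pi i\an{\la,\beta}}\Big)$$
is the eigenfunction of $\Delta_k$ of this form. The sum runs over nonzero sums of positive coroots. The series converges in the interior of $\Omega$, continues to $\wt U$, and is holomorphic in $(a,k)$.

We turn power series in $a$ into cohomology classes on $\BB$ by the rule $2\pi i\an{\mu,a}\mapsto c_1(\OO(\mu))$. Define $Z_k(\la):K\to\Ce$ by
\begin{equation}\label{Z}
Z_k(\la)(E\an m)=e^{\pi ik(m-N)}\int_\BB\Phi_k(a;\la)\prod_{\al>0}
\frac{\Gamma(1+\an{\al,a})\,\Gamma(1+k)}{\Gamma(1+k+\an{\al,a})}\ \ch(E)\td(\BB)
\end{equation}
for $E\in D^b(Coh(\BB))$. The integral of a series $g(a)$ is the value at $a=0$ of $\sum_w g(wa)/\prod_{\al>0}2\pi i\an{\al,wa}$. So each function $Z_k(F)$ solves the Heckman--Opdam system with spectral parameter zero.

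\begin{Rem}
By \cite{BMO} this system is the equivariant quantum differential equation of $X$, and $e^{-2\pi ik\an{\la,\crho}}\Phi_k$ is the small $J$-function. Apply Riemann--Roch to the zero section and use the reflection formula for $\Gamma$. Then \eqref{Z} becomes Iritani's quantum central charge $\int_XJ\cdot\widehat\Gamma_X\cdot\ch$ of \cite{Ir}, up to a constant depending on $k$. The proofs use only \eqref{Z}. For $k=0$ we get the polynomial $\chi(F\otimes\OO(\la))$ of \cite{ABM}.
\end{Rem}

\begin{Lem}\label{charge}
Let $k\geq0$.

a) We have $Z_k(b\la)(bF)=Z_k(\la)(F)$ for $b\in B_{aff}$.

b) The map $F\mapsto Z_k(F)$ is injective on $K_k=K\otimes_{v=e^{\pi ik}}\Ce$. For $S\in\Irr(A)$ the function $Z_k(S)$ is real on $A$.

c) Let $t$ be an equation of a wall of $A$ which is positive on $A$. Let $\la$ tend to a point $\la'$ of the complexified wall near the open face of $A$, with $|\arg t|\leq\pi$. Then
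$$t^{-1-2k}Z_k(\la)(L)\to c_L(k,\la'),\qquad Z_k(\la)(M)\to c_M(k,\la')$$
for light $L$ and heavy $M$, locally uniformly in $(k,\la')$. The limits are holomorphic. For no $k\geq 0$ does one of them vanish identically in $\la'$.
\end{Lem}

\begin{proof}
a) For $b=\theta_\mu$ this is clear from \eqref{Z}. The series $\Phi_k$ is the Harish-Chandra series of multiplicity $1+k$ times the $(1+2k)$-th power of the Weyl denominator. Since $\td(\BB)=e^\rho$, the expansion of the hypergeometric function ${\bf F}$ in Harish-Chandra series \cite[Chapter 4]{HS} gives
\begin{equation}\label{triv}
Z_k(\la)(\eps^0)=C_k\prod_{\al>0}\big(\sin\pi\an{\la,\ca}\big)^{1+2k}\cdot{\bf F}(0,1+k;2\pi i\la),\qquad C_k>0,
\end{equation}
on $A_0$. The last factor is holomorphic and $W$-invariant near $0$. It is also even, and real for real $\la$. This gives the claim for $b=T_s^{\pm1}$, $s\neq s_0$, and $F=\eps^0$. By \eqref{bern} it holds for $T_s$ and all $\eps^\mu$ with $\an{\mu,\ca}\in\{0,-1\}$, and these classes span.

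b) Up to an exponential factor, the leading term of $Z_k(F)$ in $\Omega$ is the pairing of $e^\la$ with an invertible multiple of $\ch(F)$. Since $H^2(\BB)$ generates $H^*(\BB)$, this proves injectivity.

Let $\beta$ be the involution of $K$ which fixes $\Irr(A_0)$ and inverts $v$. By Lemma \ref{wall}, $\beta T_s\beta=T_s^{-1}$. The lifting of complex conjugation to $\wt U$ which fixes $A_0$ also inverts every $T_s$. So $\overline{Z_k(\bar\la)(\beta F)}$ satisfies a) as well. It agrees with $Z_k$ on $\eps^0$ by \eqref{triv}. Since $\eps^0$ generates $K_k$ under $B_{aff}$, the two coincide.

c) For $2k\notin\Zet$, every solution near a generic point of the wall has the form $h_1+t^{1+2k}h_2$, with $h_1,h_2$ holomorphic and reflection invariant \cite[Chapter 4]{HS}. We may assume that $A$ lies above the wall. The local braid generator multiplies $[L]$ by $-v^2$ and fixes $(v+v^{-1})[M]+[M']$. So by a), the functions
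$$t^{-1-2k}Z_k(L),\qquad g_k=2\cos(\pi k)Z_k(M)+Z_k(M')$$
are holomorphic and reflection invariant for generic $k$. By continuity of Laurent coefficients, they are holomorphic in $(k,\la)$ for all $k$ near $\RE_{\geq0}$. This gives the limits; near half-integers we use Cauchy's formula in $k$.

The leading part of $\Delta_k$ at the wall is proportional to $\partial_t^2-2kt^{-1}\partial_t$. So the leading term of a nonzero solution is a multiple of $t^0$ or of $t^{1+2k}$, without logarithm. Together with b), this gives $c_L\not\equiv0$. If $k\notin\frac12+\Zet$, then $g_k\neq 0$ has even order along the wall. That order must be $0$, so $c_M\not\equiv0$. If $k\in\frac12+\Zet$, l'H\^opital's rule gives $Z_k(M)=h+c\log t\cdot Z_k(M')$ with $h$ holomorphic and $c\neq0$. As $M'\neq0$, the term $t^{1+2k}\log t$ occurs. So the leading term is a multiple of $t^0$.
\end{proof}

\subsection{The main result}
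The \emph{constituents} of $F\in\CC$ are the shifted simple objects $S\an m[n]$ occurring in its $\tau_{A_0}$-cohomology. We call $m$ the degree and $(m,n)$ the bidegree. Let $\|F\|$ be the number of constituents. Other alcoves give equivalent norms.

For a stability condition $\sigma=(Z,\PP)$, let $m_\sigma(F)$ be the mass of $F$, that is, the sum of $|Z|$ over its Harder--Narasimhan (HN) factors. Let $\phi^\pm_\sigma(F)$ be the extreme phases of these factors.

\begin{Def}
A stability condition $\sigma$ on $\CC$ is \emph{tame} if $C^{-1}\|F\|\leq m_\sigma(F)\leq C\|F\|$ for some $C$ and all $F$. We let $\Stab_k(\CC)$ be the space of tame stability conditions with $Z(F\an1)=e^{\pi ik}Z(F)$ and $\PP(\phi)\an1=\PP(\phi+k)$.
\end{Def}

Tameness is a strong form of the support property, and it implies local finiteness. By \cite{Br1}, the central charge map $\Stab_k(\CC)\to K_k^*$ is a local homeomorphism. So $\Stab_k(\CC)$ is a complex manifold of dimension $|W|$.

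\begin{Thm}\label{thm1}
For every real $k\geq0$ there is a unique holomorphic map $\sigma:\wt U\to\Stab_k(\CC)$ such that:
\begin{enumerate}
\item The central charge of $\sigma_\la$ is $Z_k(\la)$.
\item If $\la$ lies in an alcove $A\subset\Omega$, the stable objects of $\sigma_\la$ are the objects $S\an m[n]$ with $S\in\Irr(A)$, and their phases are $km+n$.
\end{enumerate}
This map intertwines the action of $B_{aff}$ on $\wt U$ with its action on $\CC$.
\end{Thm}

Uniqueness holds because $\wt U$ is connected and the central charge map is a local homeomorphism. Existence and equivariance are proved in section \ref{proof}.

\begin{Cor}\label{pos}
We have $Z_k(\la)(S)>0$ for all $k\geq0$, $S\in\Irr(A)$ and $\la\in A$.
\end{Cor}

\begin{Ex}
For $G=SL_2$ we have $A_0=(0,1)$ and $\Irr(A_0)=\{\OO_\BB(-1),\ \OO_\BB(-2)\an1[1]\}$. The central charges are $f(\la)$ and $f(1-\la)$, where
$$f(\la)=\frac12\int_{-\la}^{\la}(2\cos\pi u-2\cos\pi\la)^k\,du .$$
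These are twisted periods of the kind considered in \cite{Ik1}, \cite{Wa}.
\end{Ex}

\begin{Rem}
We do not treat Slodowy slices to nonzero nilpotent elements. There $\Gm$ acts nontrivially on the Springer fiber, and the large volume argument of section \ref{turn} does not apply. We also make no claim about injectivity of $\sigma$.
\end{Rem}

\section{Tame stability conditions}

In this section stability conditions need not be compatible with $\an1$. A \emph{charge} is a homomorphism $K\to\Ce$ which is bounded on simple objects. For a charge $Z'$ and a tame $\sigma$ put
$$\|Z'\|_\sigma=\sup_{F\neq0}|Z'(F)|/m_\sigma(F).$$
It suffices to take the supremum over stable $F$.

\subsection{Deformations}
We use the following consequences of \cite[Theorem 7.1, Lemma 6.4]{Br1} and of the subadditivity of mass in triangles \cite{Ik2}.
\begin{enumerate}
\item[(B1)] If $\sigma=(Z,\PP)$ is tame and $\eps=\|Z'-Z\|_\sigma$ is less than an absolute constant, then $\sigma$ deforms to a tame stability condition with charge $Z'$. All $\phi^\pm(F)$ and $\log m(F)$ change by $O(\eps)$.
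\item[(B2)] Two stability conditions with the same charge coincide if their slicings are at distance less than $1$. In particular, liftings of paths are unique.
\item[(B3)] Along a lifting $\sigma_s$ of a path $Z_s$, the speed of $\phi^\pm(F)$ and $\log m(F)$ is $O(\|\partial_sZ_s\|_{\sigma_s})$. So the lifting continues as long as this norm stays bounded.
\end{enumerate}

\begin{Lem}\label{bounded}
Let $\sigma$ be tame. The HN factors of $F$ have at most $C\|F\|$ constituents in total, and their bidegrees lie within distance $C\|F\|$ of those of $F$. Here $C$ depends only on the tameness constant. The degrees of an indecomposable object $F$ lie in an interval of length $2N\|F\|$.
\end{Lem}

\begin{proof}
The first bound is tameness. By \eqref{kos}, there is no $\Hom$ or $\mathrm{Ext}^1$ between constituents whose bidegrees are more than $2N+1$ apart. Group the constituents of the HN factors into clusters separated by such gaps. The HN filtration is then a direct sum over the clusters. A cluster containing no constituent of $F$ would give a nontrivial HN filtration of $0$. The last claim follows in the same way.
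\end{proof}

\subsection{Stability conditions near a Koszul heart}
A \emph{frame} is an alcove $A$ together with a real function $r$ on the set of all simple objects of $\tau_A$, such that
$$\Hom(S,S'[n])\neq0,\ \ n\geq1\qquad\Longrightarrow\qquad r(S')+n\geq r(S)+1 .$$
Let $\PP_r(\phi)$ be the extension closure of the objects $S[n]$ with $r(S)+n=\phi$. This is a slicing. Indeed, filter $F$ by its constituents. Two neighbors which are in the wrong order have no extension between them and can be exchanged. The objects $S[n]$ are the simple objects of the hearts of $\PP_r$.

\begin{Lem}\label{frame}
Let $r$ be a frame and $J=[a,b]$ an interval of length less than $1$. Let $Z$ be a charge such that $|Z(S)|$ is bounded away from zero and $Z(S)$ has a phase $r(S)+\eta_S$ with $\eta_S\in J$, for all simple $S$.

a) There is a unique stability condition $\sigma$ with charge $Z$ such that $\phi^\pm_\sigma(S)\in r(S)+J$ for all $S$. It depends continuously on $(r,Z)$.

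b) The HN filtration of an object of $\PP_r(\phi)$ is a filtration inside $\PP_r(\phi)$. In particular, each $S$ is semistable.

c) We have $m_\sigma(F)\geq c\sum|Z(S)|$, where the sum is over the $\tau_A$-constituents of $F$, and $c>0$ depends only on $b-a$. So $\sigma$ is tame.
\end{Lem}

\begin{proof}
Suppose first that $\sigma$ has the property in a). Then
\begin{equation}\label{close}
\phi^\pm_\sigma(F)\in\phi^\pm_r(F)+J\qquad\text{for all }F\neq0 .
\end{equation}
This gives uniqueness by (B2).

To prove b), let $E\in\PP_r(\phi)$, and let $E_1\to E\to E_2$ be its $\sigma$-truncation at a phase $u\in[\phi+a,\phi+b)$. By \eqref{close}, the $r$-phases of $E_1$ lie in $(u-b,\phi+1)$ and those of $E_2$ lie in $(\phi-1,u-a]$. The triangle then shows $\phi_r^+(E_1)\leq\phi\leq\phi_r^-(E_2)$. So it is a short exact sequence in a heart of $\PP_r$, and $E_1,E_2\in\PP_r(\phi)$.

To prove c), we may take $F$ to be $\sigma$-semistable of phase $\phi$. Its $r$-phases lie in $[\phi-b,\phi-a]$. Let $F_{>u}\to F\to F_{\leq u}$ be an $r$-truncation. The same argument shows that
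$$F_{>u}\in\PP_\sigma([u+a,\phi]),\qquad F_{\leq u}\in\PP_\sigma([\phi,u+b]).$$
Hence $|Z(F_{>u})|\leq|Z(F)|/\gamma$, where $\gamma=\cos(\pi(b-a)/2)$. Let $F_j$ be the HN factors of $F$ for $\PP_r$, with phases $u_j$. Summation by parts gives
$$\gamma\sum|Z(S)|\leq\Big|\sum_je^{-\pi iu_j}Z(F_j)\Big|\leq(1+\pi)|Z(F)|/\gamma .$$

For existence we may assume $0\in J$. Replace $\eta_S$ by $s\eta_S$ for $s\in[0,1]$, and start from $\PP_r$ at $s=0$. Semistability of all $S$ is closed along the lifting. It is open by b), applied to a slightly larger interval. By c) and (B3) the lifting reaches $s=1$. Continuity follows from (B1) and uniqueness.
\end{proof}

\subsection{A maximum principle}
We say that a collection of charges is \emph{eventually homogeneous} if there is $u$ with $|u|=1$ such that each of them satisfies $Z(S\an{m+1})=uZ(S\an m)$ for $|m|\gg0$. All collections used below have this property.

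\begin{Lem}\label{sub}
Let $\sigma_\zeta$ be a continuous family of tame stability conditions over a domain in $\Ce$, with holomorphic charge $Z(\zeta)$. Let $Z'(\zeta)$ be a holomorphic family of charges, and suppose that the pair $(Z,Z')$ is eventually homogeneous. Then $\log\|Z'(\zeta)\|_{\sigma_\zeta}$ is subharmonic.
\end{Lem}

\begin{proof}
We work locally, and rescale so that nonzero objects have mass at least $1$. For $\eps\geq0$ put
$$u_\eps(\zeta)=\sup_{F\neq0}|Z'(\zeta)(F)|/m_{\sigma_\zeta}(F)^{1+\eps}.$$
These functions are continuous by (B1), and they increase to $u_0$ as $\eps\to0$. So it suffices to treat $\eps>0$.

Fix $\zeta_0$ with $u_\eps(\zeta_0)>0$. In the supremum we may restrict to stable objects, and by tameness to those of bounded norm. By Lemma \ref{bounded} and eventual homogeneity, the ratio takes finitely many values on them. So the supremum is attained at a stable object $F$, of some phase $\phi$.

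For $\zeta$ near $\zeta_0$, take the HN factors of $F$ at $\zeta$, and then their HN factors at $\zeta_0$. The latter have phases close to $\phi$ and lie in finitely many classes, by Lemma \ref{bounded}. So their phases equal $\phi$. Since $F$ is stable at $\zeta_0$, it must be semistable at $\zeta$. Thus $\log u_\eps$ is bounded below near $\zeta_0$ by the harmonic function $\log|Z'(F)|-(1+\eps)\log|Z(F)|$, with equality at $\zeta_0$. This gives the sub-mean value inequality.
\end{proof}

Call a family \emph{periodic} if $\zeta\mapsto\zeta+1$ acts on it by a fixed autoequivalence.

\begin{Cor}\label{fill}
Let $\Sigma\subset\Ce$ be a closed strip which is compact modulo $\Zet$. Let $Z_s(\zeta)$, $s\in[0,1]$, be a smooth path of periodic holomorphic families of charges on $\Sigma$, with $(Z_s,\partial_sZ_s)$ eventually homogeneous. Then any periodic tame lifting on $(\Sigma\times\{0\})\cup(\partial\Sigma\times[0,1])$ extends to $\Sigma\times[0,1]$.
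\end{Cor}

\begin{proof}
As long as the lifting exists, Lemma \ref{sub} bounds $\|\partial_sZ_s\|$ on $\Sigma$ by its maximum on $\partial\Sigma\times[0,1]$. Apply (B3).
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{proof}

We first construct the family over half-planes. Fix a regular dominant $\omega$ in the root lattice. Fix a point $x$ of an alcove such that the line $x+\RE\omega$ contains no point lying on two hyperplanes. Write $\la=x+\zeta\omega$. The real $\zeta$ with $\la\notin U$ are called \emph{wall points}. Let $\HH$ be the half-plane $\im\zeta\leq0$ with the wall points removed; it maps to $\Omega$.

The rescaled charge $Z^\flat_k(\la)=e^{-2\pi ik\an{\la,\crho}}Z_k(\la)$ is periodic with respect to twisting by $\OO(\omega)$. Liftings of $Z_k^\flat$ and of $Z_k$ correspond to each other under the usual action of $\Ce$ on stability conditions.

\subsection{Standard stabilities near the real line}\label{std}
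Call $k$ \emph{good} if the following holds for all $\kappa\in[0,k]$. The functions $Z_\kappa(S)$, $S\in\Irr(A)$, are positive on the intersection of the line with each alcove $A$, and the limits $c_S$ of Lemma \ref{charge}(c) are positive at the wall points. By Lemma \ref{charge} and periodicity, this is an open condition on $k\geq0$. The value $0$ is good by \cite[Proposition 1(a,b)]{ABM} and Hopf's boundary lemma, since $Z_0(S)$ is harmonic.

Let $k$ be good. Let $\Gamma$ be the real line, indented into $\HH$ by semicircles of a small radius around the wall points. Let $\kappa:\RE\to[0,k]$ have Lipschitz constant $O(\eta)$, and put $\psi(m)=\int_0^m\kappa$. Consider a continuous periodic family of charges $Z(\zeta)$ such that
\begin{equation}\label{near}
Z(\zeta)(S\an m)=e^{\pi i\psi(m)}\big(Z^\flat_{\kappa(m)}(\la)(S)+O(\eta)\big).
\end{equation}
Here $\zeta$ lies within distance $\eta$ of one period of $\Gamma$, and $S$ runs over the sets $\Irr(A)$ for the alcoves met by that period. We choose the radius first, and then take $\eta$ sufficiently small.

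For $\zeta\in\Gamma$, let $A$ be an alcove whose closure contains $\re\la$. On the real segments put $\vartheta(S)=0$ for all $S\in\Irr(A)$. On a semicircle, let $t$ be the equation of the wall which is positive on $A$. Put $\vartheta(S)=\arg(t)/\pi\in[-\frac12,\frac12]$ for light $S$, and $\vartheta(S)=0$ for heavy $S$. Set
$$r(S\an m)=\psi\big(m+2\vartheta(S)-\an{\re\la,2\crho}\big).$$
This is a frame, by \eqref{kos} and because $\psi$ is nondecreasing. By goodness and Lemma \ref{charge}(c), the phase of $Z(\zeta)(S\an m)$ is close to $r(S\an m)+\vartheta(S)$. So Lemma \ref{frame} gives a stability condition, which we call \emph{standard}. The same frames serve for $\zeta$ near $\Gamma$.

\begin{Lem}\label{match}
The standard stabilities form a continuous periodic family near $\Gamma$. On a period they are tame with a constant independent of the function $\kappa$.
\end{Lem}

\begin{proof}
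The frames are periodic by \eqref{norm}. By Lemma \ref{frame}, it only remains to compare the two choices of alcove at the midpoint of a semicircle. Let $A$ lie above $A'$, and let $\sigma$ be defined using $A$, so that $\vartheta(L)=-\frac12$. We omit the common shift $\an{\re\la,2\crho}$ in the argument of $\psi$.

The object $L\an{m+2}[1]$ is $\sigma$-semistable, with phase close to $\psi(m+1)+\frac12$. The object $\wt M\an m$ lies in $\PP_r(\psi(m))$. Its charge has phase close to $\psi(m)$, because light objects have small mass. It has no light quotient, so its proper subobjects in $\PP_r(\psi(m))$ are light and have phase close to $\psi(m)-\frac12$. By Lemma \ref{frame}(b) it is semistable. These are the phases prescribed by the frame of $A'$, so Lemma \ref{frame}(a) applies.
\end{proof}

If $\kappa\equiv k$ and $Z=Z^\flat_k$, the construction works for all smaller radii too. The standard stabilities are then defined on the whole part of $\HH$ above $\Gamma$. At real points they are, after rescaling, those of Theorem \ref{thm1}(2).

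From now until section \ref{end} we work over $\overline{\mathbb F}_p$, where $p$ is large in terms of the line.

\subsection{The case $k=0$}
We use the following form of Li's theorem; see \cite[\S\S5--6]{Li}, and \cite[\S\S4--6]{LLL} for arbitrary fields. There is a continuous family of stability conditions $(Y_z,\PP_z)$, $\im z<0$, on $D^b(Coh(\Pn))$ with $Y_z=\int e^{zH}\ch$, such that:
\begin{enumerate}
\item[(P1)] $\PP_{z+1}(\phi)\otimes\OO(1)=\PP_z(\phi)$, and $\|\partial_zY_z\|\leq C_p/|\im z|$.
\item[(P2)] For each $m_0$ there is $a_0$, independent of the field, such that $\PP_z(\phi)\otimes\OO(-m)[1]\subset\PP_z(>\phi)$ for $0\leq m\leq m_0$ and $\im z\leq-a_0$.
\item[(P3)] $\OO(m)$ is semistable of phase $\frac n\pi\arg(z+m)\in(-n,0)$.
\end{enumerate}
The family is descended from a power of an elliptic curve, and we have normalized the phase of points to be $0$. The bound in (P1) is the support property there, combined with rescaling by the isogeny $[2]$. Property (P2) combines the Bayer and restriction properties. For (P3), line bundles on the power of the curve are stable. The branch of the phase is fixed by the nonzero maps $\OO(m)\to\OO_{pt}\to\OO(m)[n]$.

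\begin{Prop}\label{zero}
For $p\gg0$, the standard stabilities with charge $Z_0$ extend to a family $\sigma^0_\zeta\in\Stab_0(\CC)$ over $\HH$. As $\im\zeta\to-\infty$, the following hold uniformly.

a) Twisting by a fixed line bundle changes all $\phi^\pm(F)$ by $o(1)$.

b) $\|\partial Z_0\|\to0$ for each constant coefficient operator $\partial$ on $\h^*$ without constant term.
\end{Prop}

\begin{proof}
Let $\bar\CC$ be the ungraded version of $\CC$. Choose $\mu\in\La$ with $(\mu+\rho)/p=x+O(1/p)$. Let $\DD$ be the sheaf of crystalline differential operators on $\OO(\mu)$. By \cite[\S\S5--6]{BMR} and \cite[\S 1.6]{BM}, there is an equivalence $F\mapsto F_\mu$ from $\bar\CC$ to the derived category of coherent $\DD$-modules with nilpotent $p$-curvature. It turns twisting by $\OO(\nu)$ into twisting by $\OO(p\nu)$, and
\begin{equation}\label{dim}
\chi(F_\mu\otimes\OO(\nu))=p^NZ_0\Big(\frac{\mu+\nu+\rho}p\Big)(F).
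\end{equation}
Moreover, if $F$ is in the heart of $\tau_A$ and $(\mu+\nu+\rho)/p\in A$, then $R\Gamma(F_\mu\otimes\OO(\nu))$ lies in degree zero. Let $j:\BB\to\Pn$ be the embedding given by $\omega$, and put $\Psi(F)=j_*F_\mu$.

\emph{Step 1: the slicing $\PP_z$ pulls back along $\Psi$ for $\im z\leq-a_0$, with $a_0$ independent of $p$.}
We use Polishchuk's argument \cite[\S2.1]{Po}. On quasi-coherent derived categories, the forgetful functor from $\DD$-modules to $\OO_\Pn$-modules is conservative and has the left adjoint $\DD\otimes j^*$. The image of $\PP_z(>\phi)$ under this adjoint generates a $t$-structure. The forgetful functor is $t$-exact for it, provided the monad is right $t$-exact. In that case the $t$-structures restrict to complexes with bounded $\OO$-coherent cohomology, and to the direct summand $\bar\CC$. They then define a slicing.

The monad sends $E$ to an object filtered by the $E\otimes j_*\Sym^d\TT$, where $\TT$ is the tangent bundle. Let ${\mathfrak b}=\ker(\g\otimes\OO_\BB\to\TT)$. Then $\Sym^d\TT$ has a Koszul resolution with terms $\Sym^{d-l}\g\otimes\Lambda^l\mathfrak b$. Resolve the ideal of $\BB$ and the sheaves $j_*\Lambda^l\mathfrak b$ by sums of $\OO(-m)$ with $0\leq m\leq m_0$. Here $m_0$ is independent of $p\gg0$. Then every $j_*\Sym^d\TT$ lies in the extension closure of $\OO$ and the $\OO(-m)[l]$, $l\geq1$. So (P2) gives right exactness.

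Put $z=p\zeta$ and divide the charge by $p^N$. We get stability conditions $\bar\sigma_\zeta$ for $\im\zeta\leq-a_0/p$. By \eqref{dim} and Riemann--Roch on $\Pn$, their charge is
$$Z^{(p)}=(1+\partial^{(p)})Z_0 ,$$
where $\partial^{(p)}$ is a constant coefficient operator of order at most $N$, with no constant term and with coefficients $O(1/p)$.

\emph{Step 2: $\bar\sigma$ is standard at $\zeta=-ia_0/p$.}
Let $A$ contain $x$, let $S\in\Irr(A)$, and put $E=\Psi(S)$. Then $R\Gamma(E(d))$ lies in degree zero for $|d|\leq\eps p$, with $\eps>0$ independent of $p$. By Beilinson's resolution, $E(d)$ lies in the extension closure of the objects $\Omega^l_\Pn(l)[l]$, $0\leq l\leq n$, whenever $|d|\leq\eps p-n$.

The Koszul complex places each $\Omega^l_\Pn(l)[l]$ in the extension closure of the $\OO(-m)[q]$ with $q\geq0$. It also places it in that of the $\OO(m)[q]$ with $q\leq n$. In both cases $0\leq m\leq n+1$. Taking $d\approx-\eps p/2$ in the first description, (P3) gives $\phi^-(E)\geq-o(1)$ as $p\to\infty$. Taking $d\approx\eps p/2$ in the second gives $\phi^+(E)\leq o(1)$. By the ungraded form of Lemma \ref{frame}(a), $\bar\sigma$ is standard at this point.

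Now fix such a $p$. By (P1) and (B3), all $\bar\sigma_\zeta$ are tame. By uniqueness of liftings they are periodic and $\Gm$-invariant, and they are standard along a slight downward translate of $\Gamma$.

\emph{Step 3: passing to $\CC$.}
Let $\ell$ be prime to $p$. Since $\bar\sigma_\zeta$ is invariant under $\mu_\ell\subset\Gm$, the argument of Step 1 pulls it back to the $\Zet/\ell$-graded category. Fix $F\in\CC$ and take $\ell\gg0$. By the proof of Lemma \ref{bounded}, the HN factors of the image of $F$ have degrees in an interval of length independent of $\ell$. By \eqref{kos}, the $\Zet$-graded and $\Zet/\ell$-graded categories agree on such objects. So the HN filtration lifts to $\CC$, and $\bar\sigma_\zeta$ pulls back to a tame stability condition on $\CC$.

\emph{Step 4: large volume.}
A line bundle on $\BB$ is a direct summand of a finite complex of sums of the $\OO(-m\omega)$ placed in degrees $\leq0$; take a long truncated resolution. By (P1), twisting by this line bundle lowers $\phi^-$ by at most $o(1)$. Applying this to its inverse as well, we get a) for our family.

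For semistable $F$ consider the polynomial
$$P(\nu)=Z^{(p)}(F\otimes\OO(\nu))/Z^{(p)}(F)$$
of degree at most $N$. It satisfies $\sum_wP(w\nu)=|W|$, because $\sum_we^{w\nu}=|W|$ in $H^*(\BB)$. By a), $\arg P(\nu)\to0$ for each $\nu\in\La$, uniformly in $F$. So these polynomials stay bounded, and any limit of them takes values in $[0,|W|]$ on $\La$. Such a limit is the constant $1$. This proves b).

Finally, join $Z^{(p)}$ to $Z_0$ linearly. This path lifts near $\Gamma$ by Lemma \ref{match}, and for $\im\zeta\ll0$ by b) and (B1). It lifts in between by Corollary \ref{fill}. Properties a) and b) survive by (B1).
\end{proof}

\subsection{Changing $k$}\label{turn}
Let $\CC_m\subset\CC$ consist of the objects $F$ such that $pr_*F$ lies in degree $m$. Each $F$ has a finite filtration with factors $\Pi_mF\in\CC_m$, the graded pieces of $pr_*F$. The factors with larger $m$ are subobjects, and $\Hom(\CC_m,\CC_{m'})=0$ for $m'<m$.

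\begin{Lem}\label{top}
Let $\im\zeta\ll0$. Then every $\sigma^0_\zeta$-stable object lies in some $\CC_m$. Let $\psi$ be nondecreasing. Adding $\psi(m)$ to the phases of the stable objects in $\CC_m$ gives a stability condition with the same masses as $\sigma^0_\zeta$.
\end{Lem}

\begin{proof}
Let $F$ be stable of phase $\phi$, and let $I$ be the ideal of the zero section. The moment map gives a surjection $\g\otimes\OO_X\an2\to I$; let $Q$ be its kernel. By the Koszul resolution, $Q$ lies in the extension closure of line bundles with nonnegative cohomological shifts. So $\phi^-(F\otimes Q[1])>\phi$, by Proposition \ref{zero}(a).

The map $\g\otimes F\an2\to F$ vanishes, since $F\an2$ and $F$ are nonisomorphic stable objects of the same phase. Hence $F\otimes I\to F$ factors through $F\otimes Q[1]$ and is zero. Thus $F$ is a direct summand of $F\otimes\OO_\BB$, which is a direct sum of objects of the $\CC_m$. This proves the first claim. It follows that the functors $\Pi_m$ preserve the slicing, and so commute with HN filtrations.

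Let $F\in\CC_m$ and $F'\in\CC_{m'}$ be stable, with $m<m'$ and $\phi(F')<\phi(F)$. Then any triangle $F'\to E\to F$ splits. Indeed, applying the functors $\Pi$ shows that the first HN factor of $E$ maps isomorphically to $F$.

Now filter any object by its pieces $\Pi_m$, and refine each piece to stable factors in the order of decreasing phase. If two neighbors are out of order for the new phases, they are of the kind just considered, so they can be exchanged. Sorting in this way produces the HN filtration. The required vanishing of $\Hom$ holds because a nonzero map between stable objects lowers neither $m$ nor the old phase.
\end{proof}

\begin{Prop}\label{disc}
Let $k$ be good. Then the standard stabilities with charge $Z_k^\flat$ extend to a periodic family in $\Stab_k(\CC)$ over $\HH$. If $k\leq k_1$, then every derivative of $Z_k^\flat$ in $\la$ has bounded norm on $\im\zeta\leq-y_0$. Here $y_0$ and the bounds depend on $k_1$ but not on $k$.
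\end{Prop}

\begin{proof}
Choose a smooth nonincreasing function $\xi$ which equals $1$ on $\RE_{\leq0}$ and $0$ on $\RE_{\geq1}$. For small $\eta>0$ and $R\geq-1/\eta$ put
$$\kappa_R(m)=k\,\xi\big(\eta(|m|-R)\big),\qquad\psi_R(m)=\int_0^m\kappa_R .$$
Define a periodic holomorphic family of charges by
$$Z^R(\zeta)(E\an m)=e^{\pi i\psi_R(m)}Z^\flat_{\kappa_R(m)}(\la)(E),\qquad E\in D^b(Coh(\BB)).$$
It is eventually homogeneous. For $R=-1/\eta$ it equals $Z_0$. For $R\geq0$ it equals $Z^\flat_k$ on $\CC_m$ with $|m|\leq R$.

The charges $Z^R$ satisfy \eqref{near}, so they have standard liftings on $\Gamma$. Next let $F\in\CC_m$ be $\sigma^0_\zeta$-stable. By \eqref{Z} and Proposition \ref{zero}(b),
$$Z^R(\zeta)(F)=e^{\pi i\psi_R(m-N)}Z_0(\la)(F)\big(1+O(\eta)+o(1)\big)$$
as $\im\zeta\to-\infty$. This is uniform in $F$, $R$ and $k\leq k_1$. So Lemma \ref{top} and (B1) give liftings for $\im\zeta\leq-y_0$. They are continuous in $R$, and their masses are within a factor $2$ of those of $\sigma^0_\zeta$.

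By Corollary \ref{fill} we obtain liftings $\sigma^R_\zeta$ on the strip between $\Gamma$ and $\im\zeta=-y_0$, for all $R$. On the boundary of the strip, $\|\partial_\zeta Z^R\|$ is bounded independently of $R$. By Lemma \ref{sub} the same holds inside. So by (B3), the $\sigma^R_\zeta$ are tame and Lipschitz in $\zeta$, uniformly in $R$.

Fix $\zeta$ and $F$. We claim that the HN filtration of $F$ is independent of $R$ for $R\gg0$. Take $R_0$ large, and let $E$ be an HN factor of $F$ at $R_0$. By Lemma \ref{bounded}, the HN factors of $E$ at any $R$ have bounded degrees, with a bound independent of $R_0$. So their charges are constant on $[R_0,\infty)$. The set of $R\geq R_0$ for which $E$ is semistable is closed. It is also open: a destabilizing subobject at a nearby value is a subobject in a fixed heart, and its charge does not change. This proves the claim.

So the $\sigma^R_\zeta$ converge to a continuous family of tame stability conditions with charge $Z^\flat_k$, which is standard on $\Gamma$. It lies in $\Stab_k(\CC)$ there, and hence everywhere, by uniqueness of liftings. The bounds on derivatives follow from \eqref{Z}, Proposition \ref{zero}(b) and the comparison of masses.
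\end{proof}

\subsection{Positivity property}

\begin{Prop}\label{good}
Every $k\geq0$ is good.
\end{Prop}

\begin{proof}
Suppose that all $k<k_1$ are good, where $k_1>0$. By openness, it suffices to show that $k_1$ is good. Take $0<k<k_1$, and let $\sigma_\zeta$ be the family of Proposition \ref{disc}, rescaled to have charge $Z_k$.

Fix a real $\zeta_0$ and a real constant coefficient operator $\partial$ of order $d$. If $\zeta_0$ is a wall point, assume that $\partial$ involves only directions tangent to that wall. Choose a real trigonometric polynomial $g$ of period $1$ with $g(\zeta_0)=1$, which vanishes to order at least $d$ at all wall points outside $\zeta_0+\Zet$. Consider the periodic function
$$u(\zeta)=\log\|g(\zeta)\,\partial Z_k(\la)\|_{\sigma_\zeta},$$
and extend it to the upper half-plane by $u(\bar\zeta)=u(\zeta)$. Off the real line it is subharmonic, by Lemma \ref{sub}.

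Near a real point of an alcove $A$, the actual phases of the simple objects form a frame. This uses \eqref{kos} and $k>0$. So all stable objects there are shifts of simple ones, and
$$u=\max_{S\in\Irr(A)}\log\big|g\,\partial Z_k(S)/Z_k(S)\big| .$$
By Lemma \ref{charge}(b), this expression is invariant under conjugation. So $u$ is subharmonic there too. Near a wall point, $u$ is bounded above, by Lemma \ref{frame}(c), Lemma \ref{charge}(c) and the choice of $g$. So these singularities are removable.

The maximum principle on $|\im\zeta|\leq y_0$ now bounds $u$ by a constant independent of $k<k_1$. Let $f_k$ be $Z_k(S)$ if $\zeta_0$ is not a wall point, and $c_S(k,\cdot)$ if it is. We obtain
$$|\partial f_k(\la_0)|\leq C_\partial\,|f_k(\la_0)|,\qquad\la_0=x+\zeta_0\omega .$$
Let $k\to k_1$. If $f_{k_1}(\la_0)=0$, then all derivatives of $f_{k_1}$ vanish at $\la_0$. This contradicts Lemma \ref{charge}(b,c). So $f_{k_1}(\la_0)>0$.
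\end{proof}

The lines we allow are dense, so $Z_k(S)\geq0$ on $A$. This function is a nonzero eigenfunction of the elliptic operator $\Delta_k$. By the strong maximum principle it is positive on $A$. This proves Corollary \ref{pos}.

\subsection{End of proof of the Theorem}\label{end}
We first obtain an estimate which depends neither on the line nor on $p$. Let $d(\la)$ be the distance from $\la\in A$ to the walls. The first order coefficients of $\Delta_k$ are $O(1/d)$. So Harnack's inequality and the interior gradient estimate give
$$|\nabla Z_k(S)|\leq C\,Z_k(S)/d\qquad\text{on }A.$$
By Lemma \ref{charge}(a), one constant serves for all alcoves.

Put $\delta(\la)=\prod_{\al>0}(1-e^{-2\pi i\an{\la,\ca}})$, and let $\partial$ be the derivative along a real unit vector. Then $\|\delta\,\partial Z_k\|\leq C$ at all real points of $\HH$. This norm is bounded on $\HH$: near wall points as in the last proof, and at infinity by Proposition \ref{disc}. Lemma \ref{sub} and the Phragm\'en--Lindel\"of principle give
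\begin{equation}\label{star}
\|\partial Z_k(\la)\|_{\sigma_\la}\leq C/|\delta(\la)|\qquad\text{on }\HH,
\end{equation}
where $C$ depends only on $G$ and $k$.

Next we return to characteristic zero. By \eqref{star} and (B3), along a vertical segment $\la=x-is\omega$, $0\leq s\leq s_1$, our stability conditions are tame and Lipschitz uniformly in $p$. Identify $\Ce$ with an ultraproduct of the fields $\overline{\mathbb F}_p$, compatibly with the ring of definition. Objects of bounded norm and bidegrees are twisted complexes of bounded size over the finite dimensional Ext algebra of the simple objects. So objects, morphisms and triangles over $\Ce$ are ultraproducts of such bounded sequences.

Declare an object over $\Ce$ semistable of phase $\phi$ if almost all its components are. By Lemma \ref{bounded}, the HN filtrations of a bounded sequence form a bounded sequence, with finitely many possible classes and phases. So we obtain tame stability conditions over $\Ce$. They lift $Z_k$ along the segment, satisfy \eqref{star}, and start at the standard stability over $x$.

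Now let $V=A_0+i\h^*_\RE\subset\wt U$. Every vertical segment starting in $A_0$ is carried into $\Omega$ by some $b_{wA_0}$, $w\in W$. This element takes standard stabilities at real points to standard ones. So a dense set of vertical segments in $V$ has liftings, and on them
\begin{equation}\label{star2}
\|\partial Z_k(\la)\|_{\sigma_\la}\leq C\prod_{\al>0}\max\big(1,|\sin\pi\an{\la,\ca}|^{-1}\big).
\end{equation}
The right hand side is locally bounded on $U$. So the liftings are uniformly tame over compact subsets of $V$. By (B1), all vertical segments lift. This defines a continuous map $\sigma:V\to\Stab_k(\CC)$ satisfying \eqref{star2}.

The intersection of $V$ with a small ball around a boundary point in $\wt U$ is convex. By \eqref{star2} and (B3), $\sigma$ is uniformly tame on it. So by (B1), $\sigma$ extends to a neighborhood of each boundary point.

The closures of the sets $bV$, $b\in B_{aff}$, tile $\wt U$. Put $\sigma_{b\la}=b(\sigma_\la)$ for $\la\in V$. By Lemma \ref{charge}(a), this has central charge $Z_k$. It remains to check that the extensions from different tiles agree.

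Up to the action of $B_{aff}$, two tiles adjacent in codimension one are the tubes over adjacent alcoves $A,A'\subset\Omega$. They meet along the convex set where $\re\la$ lies in the common open face and $\im\an{\la,\ca}<0$; here $\al$ is the positive root of that wall. By Lemma \ref{match}, which holds over $\Ce$ as well, the two extensions agree at a point of this set. So they agree on all of it. Any two tiles whose closures contain a given point are joined by a chain of such adjacencies near that point. Hence the extensions agree everywhere.

We have obtained a continuous $B_{aff}$-equivariant map $\wt U\to\Stab_k(\CC)$ satisfying (1) and (2). It is holomorphic because $Z_k$ is. \qed

\end{document}
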